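# Vandermonde matrices with arbitrary nodes in the disk, and the sharp Montgomery–Vaaler and Carleson inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound every singular value of a rectangular Vandermonde matrix with nodes in the closed unit disk, from above and below, by one explicit geometric quantity. No separation is assumed, the constants do not depend on the size of the matrix, and the bounds locate the exact oversampling threshold for stability.

The main tool is a pair of Schur-complement inequalities for Cauchy matrices. They also determine two optimal constants: $2\pi e$ in the Montgomery–Vaaler inequality (previously at most $84$), and $e$ in Carleson's embedding theorem (previously at most $2e$). Finally, they extend the sharp large sieve to nodes of arbitrary moduli, and lower the constant in the Montgomery–Vaughan weighted Hilbert inequality from $4.1325$ to $3.36$.

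## 1. Known and new results

### 1.1. Singular values

Let $Z$ be a set of $K$ points in the closed unit disk, and let $V=(z^n)_{0\le n<N,\ z\in Z}$. Let $A$ be $V$ with its columns scaled to unit length. Write $\sigma_1\ge\dots\ge\sigma_K$ for the square roots of the eigenvalues of $A^*A$, and $\kappa$ for the spectral condition number.

For nodes in the disk, Bazán [3] gave an implicit bound for $\kappa(V)$. Aubel and Bölcskei [1] gave an explicit one. When the moduli differ, it requires the normalized arguments to be more than $26/N$ apart.

More is known on the circle. Separated nodes are treated in [16, 15, 4], and separated clusters in [13, 9, 2]. Li [12] gives multiscale lower bounds for $\sigma_K$ when $N\ge6K$. Shah and Urschel [25] study exponential rates for Fourier submatrices. I know of no two-sided geometric estimate that covers all configurations uniformly in $N$ and $K$.

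Let $[w,w']=|w-w'|/|1-w\overline{w'}|$. For a finite set $W$ in the open disk, put
$$\Delta(W)=\min_{w\in W}\prod_{w'\in W\setminus w}[w,w'],\qquad \Delta_m(W)=\max_{S\subset W,\ |S|=m}\Delta(S),$$
$$\Omega(W)=\max_{w\in W}\sum_{w'\in W}\big(1-[w,w']^2\big).$$
The quantity that governs $\sigma_m$ is
$$\Phi_m(M)=\inf_{0<s<1}s^{-M}\Delta_m(sZ)\in[0,1].$$

**Theorem 1.** Let $0<\theta<1$ and $\gamma>1/(1-\theta)$. There is $c=c(\theta,\gamma)>0$ such that, for all $N$, all $Z$ and all $1\le m\le K$,
$$c\,\Phi_m(\theta N)^{\gamma}\le\sigma_m\le2\sigma_1\Phi_m(N),$$
$$\frac1{2\Phi_K(N)}\le\kappa(A)\le\frac1{c\,\Phi_K(\theta N)^{\gamma}}.$$
Moreover, $\sigma_1^2$ equals $\Omega(e^{-1/N}Z)$ up to absolute constant factors.

Thus a positive lower bound on $\Phi_K(N)$ is necessary for stability with $N$ rows. It is sufficient with $(1+\varepsilon)N$ rows, for any $\varepsilon>0$. Taking $\theta$ small instead brings the exponent $\gamma$ arbitrarily close to $1$.

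For the $K$-th roots of unity, $\Delta(sZ)=Ks^{K-1}(1-s^2)/(1-s^{2K})$. So $\Phi_K(M)$ is $1$ for $M\ge K-1$ and $0$ otherwise. The case $K=N+1$ shows that $\theta=1$ cannot be allowed.

The theorem also covers the unscaled matrix. If $\nu$ is the ratio of the largest to the smallest column norm of $V$, the proof gives
$$\max\{\nu,\,1/(2\Phi_K(N))\}\le\kappa(V)\le\nu\,\kappa(A).$$

On the circle, below the critical density, there is no loss in the exponent.

**Theorem 2.** Let $Z$ lie on the unit circle, and let $0<\varepsilon<1$ and $1\le L\le N$. Suppose every half-open arc of length $2\pi L/N$ contains at most $(1-\varepsilon)L$ nodes. Then $C^{-L}P_m\le\sigma_m\le C^LP_m$ for all $m$, where $C=C(\varepsilon)$ and
$$P_m=\max_{S\subset Z,\ |S|=m}\ \min_{z\in S}\prod_{z'\in S\setminus z}\min\Big\{1,\frac{N|z-z'|}{L}\Big\}.$$

### 1.2. Hilbert inequalities and the large sieve

Let $\lambda_n$ be finitely many (at least two) distinct reals. Put $\delta_n=\min_{m\ne n}|\lambda_m-\lambda_n|$. For dampings $\beta_n\ge0$, put
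$$Q_\beta(a)=\sum_{m\ne n}\frac{a_m\overline{a_n}}{\beta_m+\beta_n+i(\lambda_m-\lambda_n)}.$$
Montgomery and Vaughan [18] proved
$$|Q_0(a)|\le\frac{\pi}{\min_n\delta_n}\sum|a_n|^2,\qquad |Q_0(a)|\le C_0\sum\frac{|a_n|^2}{\delta_n}.\tag{1}$$

The best known upper bound for the optimal $C_0$ is Preissmann's $4.1325\ldots$, from 1984 [20]. Selberg claimed $3.2$, but no proof survives (see [27]). Rodgers [22] recently proved $C_0>\pi$.

Montgomery and Vaaler [17] proved $|Q_\beta(a)|\le84\sum|a_n|^2/\delta_n$. This constant is what limits [1], whose authors ask whether it can be brought close to the undamped value $\pi$. The answer is no for the upper bound and yes for the lower bound.

**Theorem 3.**

(a) We have $|Q_\beta(a)|\le2\pi e\sum|a_n|^2/\delta_n$, and the constant $2\pi e$ is optimal.

(b) Suppose $|Q_0(a)|\le\sum d_n|a_n|^2$ for all $a$. Then, for all $\beta$ and $a$,
$$-\sum d_n|a_n|^2\le Q_\beta(a)\le\sum\frac{e^{2\beta_nd_n}-1}{2\beta_n}|a_n|^2,$$
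where the fraction means $d_n$ if $\beta_n=0$.

(c) The second inequality in (1) holds with $C_0=\frac76+\frac{2\pi^2}9<3.36$.

Part (c) is within $7\%$ of optimal. I do not determine the optimal $C_0$ or reach Selberg's $3.2$.

**Theorem 4 (large sieve in the disk).** Let $z_k=r_ke^{2\pi i\xi_k}$, $1\le k\le K$, with $K\ge2$ and $0<r_k\le1$. Let $\eta_k=\min_{j\ne k}\operatorname{dist}(\xi_k-\xi_j,\mathbb Z)$, and assume $\eta=\min_k\eta_k>0$. Take either $d_k=1/(2\eta)$ for all $k$, or $d_k=0.535/\eta_k$ for all $k$. Then
$$\sum_k\Big(\int_{-1}^{N-d_k}r_k^{2t}\,dt-d_kr_k^{-2}\Big)|x_k|^2\le\|Vx\|^2\le\sum_k\Big(\int_{-d_k}^{N-1}r_k^{2t}\,dt+d_kr_k^{2N-2}\Big)|x_k|^2.$$

On the circle, the first choice gives the weights $N+1-1/\eta$ and $N-1+1/\eta$. These are the lower bound of [4] and the sharp Selberg–Cohen large sieve [16].

### 1.3. Carleson's embedding theorem

**Theorem 5.** For every positive measure $\mu$ on the open disk and every $f\in H^2$,
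$$\int|f|^2\,d\mu\le e\,\|f\|_{H^2}^2\sup_{w\in\operatorname{supp}\mu}\int\frac{1-|w|^2}{|1-\overline wz|^2}\,d\mu(z).$$
The constant $e$ is optimal, even if the supremum is taken over the whole disk.

The best previous constant known to me is $2e$, due to Petermichl, Treil and Wick [19].

### 1.4. Sources of ideas

The inductions below are modelled on the Heilmann–Lieb recursion for matchings [7] and on the Dobrushin–Shearer criterion for lattice gases (see [24]). Determinants of undamped Hilbert matrices were studied in [21]. The spacing estimate in §3.3 refines a lemma of Preissmann and Shan (see [27]).

Realizing a martingale at widely separated scales, as in §4, was used by Madrid [14] for the centered maximal operator. Section 6 uses ideas of Shapiro–Shields [26] and Hruščëv–Nikol'skii–Pavlov [8].

## 2. Two inequalities for Cauchy matrices

Let $\rho_n=\beta_n+i\lambda_n$ be distinct points with $\beta_n>0$. Let $G_{mn}=1/(\rho_m+\overline{\rho_n})$. This is the Gram matrix of the functions $e^{-\rho_nt}$ in $L^2(0,\infty)$.

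Let $H$ be $G$ with its diagonal replaced by zero, so that $H$ is the matrix of $Q_\beta$. Let $\Gamma$ be $G$ rescaled to have unit diagonal, and put
$$\omega_{mn}=|\Gamma_{mn}|^2=4\beta_m\beta_n|G_{mn}|^2.$$
A subscript $S$ denotes a principal submatrix.

**Lemma 6.** Let $n\notin S$ and $g=(H_{mn})_{m\in S}$. Let $D$ be a real diagonal matrix.

(a) If $M=(D+H)_S\succ0$, then
$$g^*M^{-1}g\le\sum_{m\in S}|g_m|^2(M^{-1})_{mm}.$$
If instead all dampings vanish and the $\lambda$'s are distinct, equality holds.

(b) If $M=(D-G)_S\succ0$, then
$$1+2\beta_ng^*M^{-1}g\le\prod_{m\in S}\Big(1+\omega_{mn}\big(D_m(M^{-1})_{mm}-1\big)\Big).$$

*Proof.* Put $x_m=(M^{-1})_{mm}$, $b_m=(\rho_m-\rho_n)/(\rho_m+\overline{\rho_n})$ and $B=\operatorname{diag}(b_m)_{m\in S}$. Direct calculation gives
$$G_S-BG_SB^*=2\beta_ngg^*,\qquad 1-|b_m|^2=\omega_{mn}.\tag{2}$$

(a) Write $G_S=M+E$, with $E$ diagonal. Multiply (2) by $M^{-1}$ and take the trace:
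$$2\beta_ng^*M^{-1}g=|S|-\|M^{-1/2}BM^{1/2}\|_{HS}^2+\sum_m(1-|b_m|^2)E_mx_m.$$
The matrix $M^{-1/2}BM^{1/2}$ has eigenvalues $b_m$. By Schur's inequality, its squared Hilbert–Schmidt norm is at least $\sum|b_m|^2$. Also $1\le M_{mm}x_m$. Hence the right side is at most
$$\sum_m(1-|b_m|^2)(1+E_mx_m)\le\sum_m(1-|b_m|^2)G_{mm}x_m=2\beta_n\sum_m|g_m|^2x_m.$$

In the undamped case, let $Y=\operatorname{diag}(1/(\lambda_m-\lambda_n))$. Then $gg^*-\operatorname{diag}(|g_m|^2)=-i(YM-MY)$. Equality follows because $\operatorname{tr}\big(M^{-1}(YM-MY)\big)=0$.

(b) Put $F=D_S(|B|^{-2}-I)\succeq0$. By (2), $M+2\beta_ngg^*=B(M+F)B^*$. Take determinants and apply Hadamard's inequality:
$$1+2\beta_ng^*M^{-1}g=|\det B|^2\det(I+F^{1/2}M^{-1}F^{1/2})\le\prod_m|b_m|^2(1+F_mx_m).$$
Each factor equals $1+\omega_{mn}(D_mx_m-1)$. ∎

We use the following standard fact repeatedly. A positive definite matrix bordered by one row and column stays positive definite exactly when the Schur complement is positive. That complement is the reciprocal of the new diagonal entry of the inverse.

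When $(D-G)_S\succ0$, write $q_m(S)=D_m\big((D-G)_S^{-1}\big)_{mm}-1>0$. Lemma 6(b) gives the following inductive step, for any $q>0$:
$$2\beta_nD_n\ge\Big(1+\frac1q\Big)\prod_{m\in S}\big(1+\omega_{mn}q_m(S)\big)\ \Longrightarrow\ (D-G)_{S\cup n}\succ0\ \text{ and }\ q_n(S\cup n)\le q.\tag{3}$$
Indeed, the Schur complement is $D_n-(1+2\beta_ng^*M^{-1}g)/(2\beta_n)$, which is at least $D_n/(1+q)$.

**Corollary 7.** For any numbers $q_n>0$,
$$\Gamma\preceq\operatorname{diag}(T_n),\qquad T_n=\Big(1+\frac1{q_n}\Big)\prod_{m\ne n}(1+\omega_{mn}q_m).$$

*Proof.* Take $D_n=T_n/(2\beta_n)$. By (3) and induction on $|S|$, we have $(D-G)_S\succ0$ and $q_n(S)\le q_n$ for all $n\in S$. ∎

The substitution $\rho=(1-w)/(1+w)$ transfers Corollary 7 to the disk. Up to conjugation by a diagonal unitary matrix, $\Gamma$ becomes the Gram matrix of the normalized $H^2$ kernels at the points $w_n$. In that setting $\omega_{mn}=1-[w_m,w_n]^2$.

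## 3. The inequalities in Theorems 3 and 5

By continuity, we may assume in Theorem 3(a) and (b) that all $\beta_n>0$.

### 3.1. Carleson's embedding

First let $\mu$ have finite support, with mass $q_n(1-|w_n|^2)>0$ at $w_n$. Normalize the supremum in Theorem 5 to be $1$. This says that $\sum_m\omega_{mn}q_m\le1$ for every $n$, with the term $m=n$ included. Therefore
$$T_n=q_n^{-1}\prod_m(1+\omega_{mn}q_m)\le e/q_n.$$
The inequality $\Gamma\preceq\operatorname{diag}(e/q_n)$ is the dual form of
$$\sum q_n(1-|w_n|^2)|f(w_n)|^2\le e\|f\|^2.$$

For general $\mu$, restrict it to a compact disk and approximate by finitely supported measures carried by $\operatorname{supp}\mu$. The integrands are uniformly continuous there, so the inequality passes to the limit. Then exhaust the open disk. ∎

### 3.2. Proof of Theorem 3(b)

Let $H^0$ be the undamped matrix and $J_{mn}=(\lambda_m-\lambda_n)^{-2}$. After an arbitrarily small increase of the $d_n$, we may assume $\operatorname{diag}(d)+H^0\succ0$. Let $x_n(S)>0$ be the $(n,n)$ entry of $(\operatorname{diag}(d)+H^0)_S^{-1}$. The equality case of Lemma 6(a) gives
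$$\frac1{x_n(S)}=d_n-\sum_{m\in S\setminus n}J_{mn}\,x_m(S\setminus n).\tag{4}$$

Note that $|H_{mn}|^2\le J_{mn}$. By Lemma 6(a), (4) and induction on $|S|$, the matrix $(\operatorname{diag}(d)+H)_S$ is positive definite, and the $(n,n)$ entry of its inverse is at most $x_n(S)$. This proves the lower bound.

For the upper bound, take $D_n=e^{2\beta_nd_n}/(2\beta_n)$. We claim that $(D-G)_S\succ0$ and $q_n(S)\le x_n(S)/(2\beta_n)$ for all $n\in S$. This follows by induction from (3), because (4) and $1+t\le e^t$ give
$$\Big(1+\frac{2\beta_n}{x_n(S)}\Big)\prod_{m\in S\setminus n}\big(1+2\beta_nJ_{mn}x_m(S\setminus n)\big)\le e^{2\beta_nd_n}.$$
Thus $G\preceq D$. Subtracting the diagonal of $G$ finishes the proof. ∎

### 3.3. Proof of Theorem 3(c)

Put $c_{mn}=\delta_m\delta_nJ_{mn}\le1$ and $h(c)=\sqrt{9/16+c}-3/4$. Then $h(c)\big(\tfrac32+h(c)\big)=c$. We will show that, with $C_0=\frac76+\frac{2\pi^2}9$,
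$$\frac32+\sum_{m\ne n}h(c_{mn})\le C_0\quad\text{for every }n.\tag{5}$$

Assume (5), and take $d_n=C_0/\delta_n$. We show by induction on $|S|$ that $(\operatorname{diag}(d)+H^0)_S\succ0$ and
$$\frac{\delta_n}{x_n(S)}\ge\frac32+\sum_{m\notin S}h(c_{mn})\qquad(n\in S).$$
The induction hypothesis gives $x_m(S\setminus n)\le\delta_m/(\tfrac32+h(c_{mn}))$. So $\delta_n$ times the Schur complement on the right of (4) is at least $C_0-\sum_{m\in S\setminus n}h(c_{mn})$. By (5), this completes the induction. Since $\overline{H^0}=-H^0$, the bound for $|Q_0|$ follows.

To prove (5), define
$$\Psi(\lambda,g)=\sum_{j\ge0}\frac g{(\lambda+jg)^2}=\int_0^\infty e^{-\lambda u}\frac{gu}{1-e^{-gu}}\,du.$$
This is increasing in $g$. On the other hand,
$$\Psi(\lambda+g,g)=\int_0^\infty e^{-\lambda u}\frac{gu}{e^{gu}-1}\,du$$
is decreasing and convex in $g$.

Translate, scale and relabel so that the given point is $\lambda_0=0$, with $\delta_0=1$. Let $1\le\lambda_1<\lambda_2<\cdots$ be the points to its right, if any. Put $g_k=\lambda_k-\lambda_{k-1}$ and $c_k=c_{0k}=\delta_k/\lambda_k^2$. Append one point by repeating the last gap, so that $\delta_k=\min(g_k,g_{k+1})$ for every original point on the right. Then
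$$c_k+\Psi(\lambda_{k+1},g_{k+1})\le c_k+\Psi(\lambda_k+\delta_k,\delta_k)=\Psi(\lambda_k,\delta_k)\le\Psi(\lambda_k,g_k).$$
Telescoping, and using $\lambda_1\ge1$ and $c_1\le\delta_1/\lambda_1$, we get
$$\sum_{k\ge2}c_k\le\Psi(\lambda_1+\delta_1,\delta_1)\le\Psi(1+c_1,c_1)\le1-\Big(2-\frac{\pi^2}6\Big)c_1.$$
The last step is convexity on $[0,1]$, where the endpoint values are $1$ and $\pi^2/6-1$.

Since $h(c)\le2c/3$,
$$\sum_{k\ge1}h(c_k)\le h(c_1)+\frac23-\frac23\Big(2-\frac{\pi^2}6\Big)c_1.$$
The right side increases on $[0,1]$, because $h'\ge2/5$ there. Its value at $c_1=1$ is $\frac{\pi^2}9-\frac16$. The points on the left obey the same bound, and (5) follows. ∎

### 3.4. The inequality in Theorem 3(a)

The lower bound for $Q_\beta$ follows from (b) and (c). For the upper bound, apply Corollary 7 with $q_n=\delta_n/(4\pi\beta_n)$. Fix $n$ and put $u=\beta_n/\delta_n$. We must show $T_n\le1+4\pi eu$.

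With $\ell_m=|\lambda_m-\lambda_n|$, we have
$$T_n\le(1+4\pi u)e^X,\qquad X=\frac1\pi\sum_{m\ne n}\frac{\beta_n\delta_m}{\beta_n^2+\ell_m^2}.$$
Consider the points on one side of $\lambda_n$. The intervals $I_m=[\ell_m-2\delta_m/3,\ \ell_m+\delta_m/3]$ have disjoint interiors and lie in $[\delta_n/3,\infty)$. The mean of $t^2$ on $I_m$ is $\ell_m^2-\ell_m\delta_m/3+\delta_m^2/9\le\ell_m^2$. By Jensen's inequality,
$$X\le\frac2\pi\int_{\delta_n/3}^\infty\frac{\beta_n\,dt}{\beta_n^2+t^2}=\frac2\pi\arctan(3u)=:X_0<1.$$

Now $3u=\tan(\pi X_0/2)\ge X_0/\big(\tfrac\pi2(1-X_0)\big)$, which implies $(1+4\pi u)X_0\le4\pi u$. Since $e^X\le1+(e-1)X_0$, we conclude that
$$T_n\le1+4\pi u+(e-1)4\pi u=1+4\pi eu.\qquad∎$$

## 4. The constants $2\pi e$ and $e$ are optimal

We work in $H^2$ of the right half-plane, with $\|F\|^2=\frac1{2\pi}\int|F(i\lambda)|^2d\lambda$ and reproducing kernel $1/(\rho+\overline w)$. The Cayley transform identifies Theorem 5 with its half-plane version. Let $P_b$ denote Poisson extension to the line $\operatorname{Re}\rho=b$.

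**Test functions.** Let $\mathbb E$ be the mean on the torus $(\mathbb R/2\pi\mathbb Z)^J$. Let $\mathbb E_k$ be the mean over the coordinates $\theta_{k+1},\dots,\theta_J$ only. For a function $\varphi$ on the torus, put
$$\varphi^R(\lambda)=\varphi(R\lambda,R^2\lambda,\dots,R^J\lambda),\qquad b_k=R^{-k-1/2}.$$
Two facts hold as $R\to\infty$.

* If $\varphi$ is Riemann integrable, then $\frac1\pi\int\varphi^R(\lambda)\frac{d\lambda}{1+\lambda^2}\to\mathbb E\varphi$. This is clear for characters. It follows in general by squeezing $\varphi$ between trigonometric polynomials.
* If $u$ is a trigonometric polynomial, then $P_{b_k}u^R-(\mathbb E_ku)^R\to0$ uniformly. Indeed, $P_{b_k}$ multiplies a character by $\exp(-b_k|\sum_jn_jR^j|)$. This tends to $1$ if $n_j=0$ for all $j>k$, and to $0$ otherwise.

Fix a real trigonometric polynomial $u$. Let $U_R$ be analytic with $\operatorname{Re}U_R(b+i\lambda)=P_bu^R(\lambda)$, and put $F_R(\rho)=e^{U_R(\rho)/2}/(1+\rho)$. Then
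$$\|F_R\|^2\to\tfrac12\mathbb Ee^u,\qquad |F_R(b_k+i\lambda)|^2=(1+o(1))\frac{\exp\big((\mathbb E_ku)^R(\lambda)\big)}{1+\lambda^2},\tag{6}$$
uniformly in $\lambda$.

**The Montgomery–Vaaler inequality.** Suppose Theorem 3(a) holds with a constant $C$. Adding the diagonal of $G$ and dualizing gives
$$\sum_n\frac{|F(\rho_n)|^2}{C/\delta_n+1/(2\beta_n)}\le\|F\|^2.$$
Take the points $\lambda_n=n\epsilon$ in a bounded interval. Choose each $\beta_n\in\{b_0,\dots,b_{J-1}\}$ to maximize $|F(\beta_n+i\lambda_n)|$. Let $\epsilon\to0$, and then let the interval grow. We obtain
$$\int\max_{k<J}|F(b_k+i\lambda)|^2\,d\lambda\le C\|F\|^2.$$
By (6),
$$\mathbb E\max_{k<J}e^{\mathbb E_ku}\le\frac C{2\pi}\,\mathbb Ee^u.\tag{7}$$

**Carleson's embedding.** Suppose Theorem 5 holds with a constant $C'$, with the supremum taken over all points. Fix an arc $I$ of normalized length $p\in(0,1)$, and put $\varphi_k=\prod_{j\le k}1_I(\theta_j)$, with $\varphi_0=1$. Let $\mu$ be the sum, over $0\le k<J$, of the measures $(1-p)\varphi_k^R(\lambda)\,d\lambda/2\pi$ on the lines $\operatorname{Re}\rho=b_k$. Its testing integral at $b+i\lambda$ is
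$$(1-p)\sum_{k<J}\frac b{b+b_k}\,P_{b+b_k}\varphi_k^R(\lambda).$$

Let $j$ be the least integer $j\ge0$ with $b>R^{-j-1}$. We bound the summands uniformly in $b$ and $\lambda$.

* For $k<j$, the summand is at most $R^{-1/2}$.
* For $k=j$ and $k=j+1$, it is at most $1$.
* For $k\ge j+2$, it is at most $p^{k-j-1}+o(1)$. To see this, discard the first $j+1$ factors of $\varphi_k$. Majorize each remaining factor by a trigonometric polynomial of mean close to $p$. All nonzero frequencies of the product have size at least of order $R^{j+2}$, so $P_{b+b_k}$ removes them in the limit.

The testing integral is therefore at most $2-p+o(1)$. By (6),
$$(1-p)\sum_{k<J}\mathbb E\big[\varphi_ke^{\mathbb E_ku}\big]\le C'(2-p)\,\mathbb Ee^u.\tag{8}$$

**The extremal choice of $u$.** By taking Fejér means, (7) and (8) extend to all bounded measurable real $u$. On the infinite torus, let $\tau$ be the first $j$ with $\theta_j\notin I$. Take $u=a\min(\tau,J)$, with $0<a<\log(1/p)$, and let $J\to\infty$. Then
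$$\mathbb Ee^u\to Y:=\sum_{k\ge0}(1-p)p^ke^{a(k+1)}<\infty.$$
On $\{\tau>k\}$ we have $\mathbb E_ku\to a\big(k+\frac1{1-p}\big)$. In (7), use the index $k=\tau-1$. By Fatou's lemma, the left sides of (7) and (8) both have lower limit at least
$$\sum_{k\ge0}(1-p)p^ke^{a(k+1/(1-p))}=e^{ap/(1-p)}Y.$$
Hence $C/2\pi$ and $C'(2-p)$ are both at least $e^{ap/(1-p)}$. Let $a\uparrow\log(1/p)$ and then $p\uparrow1$. This gives $C\ge2\pi e$ and $C'\ge e$, completing the proofs of Theorems 3 and 5. ∎

## 5. Proof of Theorem 4

By continuity, assume $r_k=e^{-\beta_k}<1$. Put $f(t)=\sum_kx_ke^{(-\beta_k+2\pi i\xi_k)t}$, so that $\|Vx\|^2=\sum_{0\le n<N}|f(n)|^2$.

Consider any finite collection of the frequencies $-2\pi(\xi_k+l)$, $l\in\mathbb Z$. Each is at distance at least $2\pi\eta_k$ from the others. By (1) or Theorem 3(c), the weights $d_k$ satisfy the hypothesis of Theorem 3(b) for these frequencies. So every $1$-periodic trigonometric polynomial $p$ with $\int_0^1|p|^2=1$ satisfies
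$$\sum_k\Big(\frac1{2\beta_k}-d_k\Big)|x_k|^2\le\int_0^\infty|f|^2|p|^2\,dt\le\sum_k\frac{r_k^{-2d_k}}{2\beta_k}|x_k|^2.$$

Let $|p|^2$ run through the Fejér kernels centered at $a\in(0,1)$. The same bounds follow for $\sum_{n\ge0}|f(n+a)|^2$. By continuity, they also hold for $a=0$ and $a=1$.

Apply the lower bound to $f(j-1+\cdot)$ with $a=1$, and the upper bound to $f(j+\cdot)$ with $a=0$:
$$\sum_kr_k^{2j-2}\Big(\frac1{2\beta_k}-d_k\Big)|x_k|^2\le\sum_{n\ge j}|f(n)|^2\le\sum_k\frac{r_k^{2j-2d_k}}{2\beta_k}|x_k|^2.$$
Subtracting the case $j=N$ from the case $j=0$ gives both inequalities. ∎

## 6. Singular values

For a finite set $W$ in the open disk, let $\mathcal K(W)$ be the matrix whose columns are the unit vectors $\sqrt{1-|w|^2}\,(w^n)_{n\ge0}$, for $w\in W$.

**Lemma 8.** The matrix $\mathcal K=\mathcal K(W)$ satisfies:

(i) $\Omega(W)\le\|\mathcal K\|^2\le e\,\Omega(W)\le e\big(1+2\log(1/\Delta(W))\big)$;

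(ii) $\sigma_m(\mathcal K)\ge\Delta_m(W)/\|\mathcal K\|$;

(iii) $\sigma_m(\mathcal KD)\le\Delta_m(W)\|\mathcal KD\|$ for every diagonal matrix $D$.

*Proof.* (i) For the first inequality, apply $\mathcal K^*$ to a column of $\mathcal K$. The second is §3.1 with all $q_n=1/\Omega(W)$. The third follows from $1-t\le\log(1/t)$.

(ii) By interlacing, we may pass to a subset and assume $m=|W|$. Let $B$ be the Blaschke product with zero set $W$. Within their span, the normalized kernels have the biorthogonal system
$$\frac1{(1-|w|^2)B'(w)}\cdot\frac{\sqrt{1-|w|^2}\,B(z)}{z-w},\qquad w\in W.$$
The first factor has modulus at most $1/\Delta(W)$. On the unit circle, the second is $B\overline z$ times the conjugate of the normalized kernel. So the inverse Gram matrix has norm at most $\|\mathcal K\|^2/\Delta(W)^2$.

(iii) Let $F_j$ be the maximum of $\prod_{\{w,w'\}\subset S}[w,w']$ over subsets $S$ of size $j$, with $F_0=F_1=1$. A maximizing set of size $m$ shows that $\Delta_m(W)\ge F_m/F_{m-1}$.

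Let $S$ be a maximizing set of size $m-1$, with Blaschke product $B$. Then $|B|\le F_m/F_{m-1}\le\Delta_m(W)$ on $W$. Let $\Pi$ project onto the orthogonal complement of the columns indexed by $S$. The reproducing kernel of $BH^2$ is $B(w)\overline{B(w')}/(1-w\overline{w'})$, so
$$\|\Pi\mathcal KDx\|=\|\mathcal KD\operatorname{diag}(B(w))x\|\le\Delta_m(W)\|\mathcal KD\|\,\|x\|.$$
Since $I-\Pi$ has rank $m-1$, (iii) follows. ∎

### Proof of Theorem 1

Let $v(z)$ be the norm of the column of $V$ indexed by $z$. Let $A_s$ be the infinite matrix with columns $((sz)^n)_{n\ge0}/v(z)$. It is a column rescaling of $\mathcal K(sZ)$. For $s=e^{-t/N}$ with $t\ge1$, the rescaling is controlled by
$$1-e^{-2}\le(1-s^2|z|^2)\,v(z)^2\le3t.\tag{9}$$
The left inequality follows from $v(z)\ge v(sz)$. For the right one, the middle term is at most $(1-|z|^2)v(z)^2+(1-s^2)N\le1+2t$.

*Upper bound.* Split the rows of $A_s$ into consecutive blocks of length $N$. Block $j$ equals
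$$s^{jN}\operatorname{diag}(s^n)_{n<N}\;A\;\operatorname{diag}(z^{jN}).$$
Consequently
$$\|A_s\|\le\frac{\sigma_1}{\sqrt{1-s^{2N}}},\qquad \sigma_m\le s^{-N}\sigma_m(A_s).\tag{10}$$
By Lemma 8(iii),
$$\sigma_m\le\sigma_1\frac{s^{-N}\Delta_m(sZ)}{\sqrt{1-s^{2N}}}.$$

Let $s_0^{2N}=1/2$. For $s\le s_0$, this gives $\sigma_m\le2\sigma_1s^{-N}\Delta_m(sZ)$. For $s>s_0$, the same follows from the bound at $s_0$, since $\Delta_m(s_0Z)\le\Delta_m(sZ)$ by the Schwarz–Pick lemma. Taking the infimum over $s$ proves the upper bound. This argument works for any column scaling of $V$.

*The largest singular value.* Take $s=e^{-1/N}$. By (9) and (10), $\sigma_1$ is comparable to $\|\mathcal K(sZ)\|$ with absolute constants. Now apply Lemma 8(i).

*Lower bound.* Assume $\phi=\Phi_m(\theta N)>0$, and put $\alpha=\theta+1/\gamma<1$. Choose $t_0=t_0(\alpha)\ge1$ so that
$$\frac{e^{-2\alpha t}}{9t}-9te^{-2t}\ge3te^{-2t}\qquad\text{for all }t\ge t_0.$$
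Set $t=t_0+\gamma\log(1/\phi)$ and $s=e^{-t/N}$. By the definition of $\phi$, there is $S\subset Z$ of size $m$ with
$$\Delta(sS)\ge\phi e^{-\theta t}\ge e^{-\alpha t}.$$
Let $\mathcal K=\mathcal K(sS)$. Lemma 8 gives $\|\mathcal K\|^2\le9t$ and $\sigma_m(\mathcal K)^2\ge e^{-2\alpha t}/(9t)$.

Put $y=\mathcal Kx$. Its tail $(y_{N+n})_{n\ge0}$ equals $\mathcal K\operatorname{diag}((sz)^N)x$, whose squared norm is at most $9te^{-2t}\|x\|^2$. Therefore
$$\sum_{n<N}|y_n|^2\ge3te^{-2t}\|x\|^2.$$
For $n<N$ we have $y_n=s^n(Aa)_n$, where $a$ is supported on $S$ and $a_z=x_zv(z)\sqrt{1-s^2|z|^2}$. By (9), $\|a\|^2\le3t\|x\|^2$. Hence $\|Aa\|\ge e^{-t}\|a\|$ on an $m$-dimensional space, and
$$\sigma_m\ge e^{-t}=e^{-t_0}\phi^\gamma.$$

*Condition number.* The lower bound for $\kappa(A)$ is the upper bound for $\sigma_K$. For the other direction, let $\phi=\Phi_K(\theta N)$. Then $\Delta(e^{-1/N}Z)\ge\phi/e$, so $\sigma_1^2\le C\log(e/\phi)$ by Lemma 8(i). Apply the lower bound for $\sigma_K$ with a slightly smaller $\gamma$ to absorb this logarithm. ∎

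### Proof of Theorem 2

Constants here depend only on $\varepsilon$. Choose $a\ge1$ with $e^{2\pi/a}(1-\varepsilon)\le1-\varepsilon/2$. Put $h=aL/N$, $s=e^{-h}$ and $\mathcal K=\mathcal K(sZ)$.

The Poisson kernel $(1-s^2)/|e^{i\vartheta}-s|^2$ has logarithmic derivative at most $1/\sinh h\le1/h$ in modulus. So its value at any point is at most $e^{2\pi/a}$ times its mean on the adjacent arc of length $2\pi L/N$. Let $B$ be the Blaschke product with zeros $s\overline z$, $z\in Z$. Summing over the nodes and using the density hypothesis gives, for $|\zeta|=1$,
$$|B'(\zeta)|=\sum_{z\in Z}\frac{1-s^2}{|\zeta-s\overline z|^2}\le(1-\varepsilon/2)N.$$

Next we use the standard proof of Bernstein's inequality for rational functions. Let $y=\mathcal Kx$ and $Y(\zeta)=\sum y_n\zeta^n$. The function $g=B\overline Y$ on the circle extends analytically to the disk; let $g_n$ be its Taylor coefficients. Differentiating $Y=B\overline g$ along the circle gives
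$$\sum n|y_n|^2=\int|B'||Y|^2\,\frac{d\vartheta}{2\pi}-\sum n|g_n|^2\le(1-\varepsilon/2)N\|y\|^2.$$
Hence $\frac\varepsilon2\|y\|^2\le\sum_{n<N}|y_n|^2\le\|y\|^2$. For $n<N$ we also have $y_n=s^n\sqrt{N(1-s^2)}\,(Ax)_n$. Together with (9), this shows that $\sigma_m$ and $\sigma_m(\mathcal K)$ agree up to a factor $C^L$.

For distinct $z,z'$ on the circle,
$$[sz,sz']^{-2}=1+\frac{4\sinh^2h}{|z-z'|^2},$$
and $\sinh h$ is comparable to $L/N$. Put $u=N|z-z'|/L$. Then both
$$1-[sz,sz']^2\qquad\text{and}\qquad\big|\log[sz,sz']-\log\min(1,u)\big|$$
are at most $C\min(1,u^{-2})$. By the density hypothesis, the sum of $\min(1,u^{-2})$ over $z'$ is at most $CL$.

It follows that $\Omega(sZ)\le CL$, and that $\Delta_m(sZ)$ and $P_m$ agree up to a factor $C^L$. Lemma 8 completes the proof. ∎
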